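\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb, amsmath, amsfonts, amsthm}
\usepackage{mathrsfs, enumitem, thmtools, thm-restate}
\usepackage[colorlinks]{hyperref}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\subjclass[2020]{Primary 14F35; Secondary 14C22, 14J29, 14N05}
\keywords{Irregularity, fundamental group, N\'eron--Severi group, extendable surface}
\title{Linear Bounds on the First Homology of Projective Varieties}
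\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\hookrightarrow\PP^r$ be a smooth complex projective variety of degree $d$ and irregularity $q$. We prove that either $q\le 2d$, or $X$ is fibered over a curve of genus at least $q-d$. The main step is a structure theorem: a smooth surface of degree $d$ with $p_g>d^2$ is an ample divisor on a normal threefold birational to a hypersurface of degree less than $\sqrt d$, and its fundamental group is generated by fewer than $3d$ elements. We also show that every smooth surface of degree $d$ deforms to one of Picard number $O(d^2)$, and that $(\NS X)[\ell^\infty]$ has $O(d)$ generators unless the pro-$\ell$ fundamental group of $X$ contains a nonabelian free pro-$\ell$ group.
\end{abstract}
\maketitle

\section{Introduction}
Let $X\hookrightarrow\PP^r$ be a smooth complex projective variety of dimension at least $2$ and degree $d$. The group $H_1(X,\ZZ)$ has rank $2q(X)$, and its torsion is dual to the torsion of the N\'eron--Severi group $\NS X$. Kweon \cite{Kwe} gave the first explicit bound on the order of $(\NS X)_\tor$, and Gu \cite{Gu} recently proved a bound $\exp(O(g\log g))$ in the genus $g$ of a curve section. Following a suggestion of Koll\'ar, Kweon also showed that $(\NS X)_\tor$ is generated by $(d-1)(d-2)$ elements.

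The last two estimates, like the classical inequality $q(X)\le g$, come from restriction to a curve. They are at least quadratic in $d$, because $g$ can be quadratic in $d$. The product of a plane curve and a line shows that $H_1(X,\ZZ)$ can really be this large. Our first result says that, for the free part, a map to a curve is the only possible cause of superlinear growth.

\begin{restatable*}{thm}{Irregularity}\label{thm:irregularity}
Let $X\hookrightarrow\PP^r$ be a smooth projective variety of dimension at least $2$ and degree $d$. If $q(X)>2d$, then $X$ has a fibration onto a curve of genus at least $q(X)-d$.
\end{restatable*}

\noindent In particular, $q(X)\le 2d$ if $X$ maps onto no curve of genus at least $2$. The earlier bounds that we know for such varieties are quadratic in $d$. The constant $2$ cannot be replaced by a number less than $1/2$ (Example~\ref{exa:sym}).

The proof rests on the following theorem, which is the main new ingredient of the paper. The geometric genus of a surface of degree $d$ can be as large as about $d^3/6$. As soon as it exceeds $d^2$, the surface comes from a much simpler threefold.

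\begin{restatable*}{thm}{Extension}\label{thm:extension}
Let $S\hookrightarrow\PP^r$ be a smooth projective surface of degree $d$ with $p_g(S)>d^2$. Then $S$ is an ample Cartier divisor, with normal bundle $\OO_S(1)$, on a normal projective threefold that is birational to a hypersurface of degree less than $\sqrt d$ in $\PP^4$. Moreover, $\pi_1(S)$ is generated by fewer than $3d$ elements.
\end{restatable*}

\noindent The threshold has the right order of magnitude. The product of a plane cubic and a plane curve of large degree has $p_g\sim d^2/72$, and its first Betti number is quadratic in $d$.

There are two consequences for N\'eron--Severi groups. The first concerns the rank. The second Betti number of a surface gives a cubic bound in $d$. After a deformation the exponent drops to $2$, which is optimal (Example~\ref{exa:rational}).

\begin{restatable*}{thm}{Rank}\label{thm:rank}
Every smooth projective surface of degree $d$ is a fiber of a smooth projective family, over an irreducible base, whose very general fiber has Picard number at most $46d^2$.
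\end{restatable*}

\noindent The second replaces the bound $(d-1)(d-2)$ by a linear one in several situations.

\begin{restatable*}{thm}{Torsion}\label{thm:torsion}
Let $X\hookrightarrow\PP^r$ be a smooth projective variety of dimension at least $2$ and degree $d$. Let $S$ be a general linear section of dimension $2$, and let $\ell$ be a prime. Then $(\NS X)[\ell^\infty]$ is generated by at most $15d$ elements in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $p_g(S)>d^2$;
\item $q(X)>2d$;
\item $S$ is not of general type;
\item the pro-$\ell$ completion of $\pi_1(X)$ contains no nonabelian free pro-$\ell$ group.
\end{enumerate}
\end{restatable*}

\noindent For instance, $(\NS X)_\tor$ has at most $15d$ generators if $\pi_1(X)$ is finite or virtually solvable. We have not been able to prove a linear bound on the number of generators for all $X$, and we give no new upper bound on the order of $(\NS X)_\tor$. In the other direction, Example~\ref{exa:elliptic} shows that this order is not bounded by $c^d$ for any constant $c$.

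Section~\ref{sec:genus} places a projection of $S$ on a hypersurface of small degree. It combines theorems of Halphen--Gruson--Peskine and Roth, as Ellingsrud and Peskine \cite{EP} did for smooth surfaces in $\PP^4$. Section~\ref{sec:extension} turns an adjoint form on $S$ into a threefold. The construction is a variant of the unprojection of Kustin--Miller and Papadakis--Reid \cite{PR}; see \cite{Lop} for a survey of the extension problem. Sections~\ref{sec:irregularity}, \ref{sec:rank} and \ref{sec:torsion} treat the irregularity, the rank and the torsion in turn.

\section{Notation}
We work over $\CC$, and varieties are irreducible and reduced. The smooth locus of a variety $V$ is $V_\sm$. Its Betti numbers are $b_i(V)$, and $e(V)$ is its topological Euler characteristic. For a smooth projective variety $X$, put $q(X)=h^0(X,\Omega^1_X)$. A \emph{fibration} is a surjective morphism with connected fibers onto a smooth projective curve. A space of holomorphic $1$-forms is \emph{isotropic} if the wedge product of any two of its elements is zero.

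Throughout, $S\hookrightarrow\PP^r$ is a smooth projective surface of degree $d$. We write $K$ for its canonical class, $H$ for its hyperplane class, $p_g=h^0(S,K)$, and $g$ for the genus of a smooth hyperplane section. Thus $g\le (d-1)(d-2)/2$.

Let $\nu\colon S\to S'\subset\PP^4$ be a general projection, or a linear inclusion if $r\le 4$. Then $\nu$ is finite and unramified, and it is injective outside a finite set. Hence $S'$ has degree $d$, and its general hyperplane section $C\subset\PP^3$ is a smooth connected curve of genus $g$.

\section{Surfaces of Large Geometric Genus}\label{sec:genus}
In this section we show that, if $p_g>d^2$, then $S'$ lies on a hypersurface whose degree is small compared with $K$. We begin with estimates valid for every $S$.

\begin{lem}\label{lem:numerical}
The following inequalities hold.
\begin{enumerate}[label=(\alph*)]
\item $h^0(S,K-kH)\ge p_g-kg$ for every $k\ge0$.
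\item $p_g\le g^2/d$.
\item $e(S)\le 12p_g+6d^2$ and $h^{1,1}(S)\le 10p_g+6d^2$.
\end{enumerate}
\end{lem}
\begin{proof}
For $k\ge1$, restriction to $C$ and Clifford's theorem give
\[ h^0(S,K-(k-1)H)-h^0(S,K-kH)\le h^0(C,K_C-kH)\le\max\{0,\,g-kd/2\}. \]
This proves (a). Summing over all $k$ gives
\[ p_g\le\int_0^\infty\max\{0,\,g-xd/2\}\,dx=g^2/d. \]

The class $K+3H$ is the determinant of the bundle of first-order jets of $\OO_S(1)$. This bundle is globally generated, so $(K+3H)^2\ge0$. Since $K\cdot H=2g-2-d$, we get
\[ -K^2\le 12(g-1)+3d\le 6d^2-15d. \]
Noether's formula now gives $e(S)\le 12p_g-12q(S)+6d^2$. Both parts of (c) follow, because $h^{1,1}(S)=e(S)-2+4q(S)-2p_g$.
\end{proof}

\begin{thm}[Halphen, Gruson and Peskine \cite{GP}]\label{thm:halphen}
Let $C\subset\PP^3$ be a smooth connected curve of degree $d$ and genus $g$. Let $t\ge1$ satisfy $t(t-1)<d$. If $C$ lies on no surface of degree less than $t$, then
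\[ g\le 1+\frac d2\left(\frac dt+t-4\right). \]
\end{thm}

\begin{thm}[Roth \cite{Rot}; see also \cite{Mez}]\label{thm:roth}
Let $S'\subset\PP^4$ be an integral surface of degree $d$. If its general hyperplane section lies on a surface of degree $s$, and $s^2<d$, then $S'$ lies on a hypersurface of degree $s$.
\end{thm}

\begin{lem}\label{lem:hypersurface}
Suppose that $p_g>d^2$. Then $d\ge5$, and $S'$ lies on an integral hypersurface $Y\subset\PP^4$ of degree $s$ such that
\begin{enumerate}[label=(\alph*)]
\item $s^2<d$,
\item $Y$ is smooth at the generic point of $S'$, and
\item $H^0(S,K-(s-4)H)\ne0$.
\end{enumerate}
\end{lem}
\begin{proof}
Lemma~\ref{lem:numerical}(b) gives $g>d^{3/2}$. Since $g<d^2/2$, we have $d\ge5$.

Let $s$ be the least degree of a surface containing $C$. Suppose that $s^2\ge d$, and put $t=\lfloor\sqrt d\rfloor\le s$. Then
\[ \frac dt+t=2\sqrt d+\frac{(\sqrt d-t)^2}{t}\le 2\sqrt d+1. \]
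Theorem~\ref{thm:halphen} gives $g\le d^{3/2}+1-3d/2$, a contradiction. Thus $s^2<d$.

By Theorem~\ref{thm:roth}, some nonzero form $F$ of degree $s$ vanishes on $S'$. No nonzero form of smaller degree does so. Hence $F$ is irreducible, and its partial derivatives do not all vanish on $S'$. So $Y=\{F=0\}$ satisfies (b).

Finally, Theorem~\ref{thm:halphen} with $t=s$ gives
\[ sg\le s+\frac d2\,(d+s^2-4s)<d^2<p_g. \]
By Lemma~\ref{lem:numerical}(a), the class $K-sH$ is effective. This implies (c).
\end{proof}

\section{Extension to a Threefold}\label{sec:extension}
In this section $p_g>d^2$, and $Y=\{F=0\}$ and $s$ are as in Lemma~\ref{lem:hypersurface}. We construct a birational model of $Y$ on which $S$ is a hyperplane section, and then bound its topology in terms of $Y$.

\begin{lem}\label{lem:pole}
There is a rational section $\sigma$ of $\OO_Y(-1)$ that is regular on $Y\setminus S'$ and has a pole of order exactly one at the generic point of $S'$.
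\end{lem}
\begin{proof}
Let $\mathscr I\subset\OO_Y$ be the ideal of $S'$. We have $\omega_Y\simeq\OO_Y(s-5)$, and $\mathscr{E}xt^1_Y(\OO_{S'},\omega_Y)$ is the dualizing sheaf $\omega_{S'}$. Dualize $0\to\mathscr I\to\OO_Y\to\OO_{S'}\to0$ and twist to obtain
\[ 0\to\OO_Y(-1)\to\mathscr{H}om(\mathscr I,\OO_Y(-1))\to\omega_{S'}(4-s)\to0. \]
The trace map $\nu_*\omega_S\to\omega_{S'}$ is generically an isomorphism. So Lemma~\ref{lem:hypersurface}(c) gives a section of $\omega_{S'}(4-s)$ that is nonzero at the generic point of $S'$. Since $H^1(Y,\OO_Y(-1))=0$, it lifts to a homomorphism $\sigma\colon\mathscr I\to\OO_Y(-1)$.

On $Y\setminus S'$, this is a regular section of $\OO_Y(-1)$. At the generic point of $S'$, the ideal $\mathscr I$ is the maximal ideal of a discrete valuation ring, so $\sigma$ has at most a simple pole. It does have a pole, because its image in $\omega_{S'}(4-s)$ is nonzero there.
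\end{proof}

Let $W'\subset\PP^5$ be the closure of the image of
\[ Y\dashrightarrow\PP^5,\qquad x\longmapsto(x_0:\dots:x_4:1/\sigma(x)). \]
Projection from $v=(0:\dots:0:1)$ maps $W'$ birationally to $Y$. It is an isomorphism over every open subset of $Y$ on which $1/\sigma$ is regular. Let $W$ be the normalization of $W'$, and let $\varphi\colon W\to\PP^5$ be the resulting finite morphism.

\begin{lem}\label{lem:section}
The ample Cartier divisor $S_0=\{x_5=0\}$ on $W$ is isomorphic to $S$, and $\varphi$ restricts to $\nu$ on it. In particular, $\varphi^*\OO(1)$ has degree $d$, and $W$ has finitely many singular points, none of them on $S_0$.
\end{lem}
\begin{proof}
Over $Y\setminus S'$, the variety $W'\setminus\{v\}$ satisfies the equation $\sigma(x)x_5=1$. Hence $W'\cap\{x_5=0\}$ is contained in $S'$ as a set. It has dimension $2$, so it equals $S'$. Near a general point of $S'$, the variety $W'$ is isomorphic to $Y$ and so is smooth, and $x_5$ vanishes to order one there. Thus $S_0$ is irreducible and generically reduced, and $S_0\to S'$ is finite and birational. A Cartier divisor on a normal variety has no embedded points, so $S_0$ is reduced. Since $S$ is the normalization of $S'$, the map $\nu$ factors as
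\[ S\longrightarrow S_0\longrightarrow S'. \]

We claim that the first map is injective. Let $w\in S_0$ be a closed point, with preimages $p_1,\dots,p_k$ in $S$. The ring $\widehat\OO_{W,w}$ is a complete normal domain of dimension $3$. By Grothendieck's connectedness theorem \cite[XIII, Th\'eor\`eme 2.1]{SGA2}, the punctured spectrum of its quotient by one equation is connected. This punctured spectrum is covered by the images of the punctured spectra of the rings $\widehat\OO_{S,p_j}$. These images are closed and nonempty. They are pairwise disjoint, because $\nu$ identifies only finitely many pairs of distinct points. Therefore $k=1$.

Now $S\to S_0$ is finite and injective, and it is unramified because $\nu$ is. So it is a surjective closed immersion onto a reduced scheme, hence an isomorphism. Finally, $W$ is smooth along the smooth Cartier divisor $S_0$, and a closed subset disjoint from an ample divisor is finite.
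\end{proof}

\begin{thm}[Goresky and MacPherson {\cite[Part II, \S1.2]{GM}}]\label{thm:lefschetz}
Let $V$ be a smooth variety of dimension $n$, and let $\psi\colon V\to\PP^N$ be quasi-finite. For a general hyperplane $\Lambda$, the pair $(V,\psi^{-1}\Lambda)$ is $(n-1)$-connected.
\end{thm}

We next find a common open subset of $Y$ and $W$. Let $E\subset Y$ be the closure of the zero divisor of $\sigma|_{Y_\sm}$, with its reduced structure. Let $G$ be the product of a nonzero partial derivative of $F$ and a general linear form. Thus $G$ has degree $s$ and does not vanish identically on $Y$. Put
\[ U=Y\setminus\bigl(E\cup\{G=0\}\bigr). \]
This is the complement of a divisor in a smooth affine variety, so it is smooth and affine. The section $1/\sigma$ has no polar divisor on $U$, hence is regular there. We may therefore regard $U$ as an open subset of $W_\sm$. Let $U_2\supset U_1$ be the intersections of $U\subset\PP^4$ with a general hyperplane and with a general plane $\Pi$ in that hyperplane.

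\begin{lem}\label{lem:open}
We have $\deg E\le d-s$, and $\pi_1(U_1)$ is generated by fewer than $3d$ elements.
\end{lem}
\begin{proof}
Let $\Gamma$ be the normalization of the integral plane curve $Y\cap\Pi$. Then $\sigma|_\Gamma$ is a rational section of a line bundle of degree $-s$. By Lemma~\ref{lem:pole}, its poles are simple and lie at the $d$ points of $S'\cap\Pi$. So it has $d-s$ zeros, counted with multiplicity. Hence $\deg E\le d-s$.

The curve $U_1$ is obtained from $\Gamma$ by removing at most $s^2+d-s$ points. Therefore $\pi_1(U_1)$ has at most
\[ (s-1)(s-2)+s^2+d-s<3d \]
generators.
\end{proof}

\Extension
\begin{proof}
The first assertion follows from Lemmas~\ref{lem:hypersurface} and~\ref{lem:section}. The preimage in $W$ of a general hyperplane of $\PP^5$ lies in $W_\sm$, and it is diffeomorphic to $S_0$ by Ehresmann's theorem. So Theorem~\ref{thm:lefschetz} gives $\pi_1(S)\simeq\pi_1(W_\sm)$. Consider
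\[ \pi_1(U_1)\to\pi_1(U_2)\to\pi_1(U)\to\pi_1(W_\sm). \]
The first two maps are surjective by Theorem~\ref{thm:lefschetz}. The last is surjective because $U$ is a dense Zariski open subset of the smooth variety $W_\sm$. Lemma~\ref{lem:open} completes the proof.
\end{proof}

The same open set controls the second Betti number. This will be needed in Section~\ref{sec:rank}.

\begin{lem}\label{lem:b2}
We have $b_2(W_\sm)\le 7d^2$.
\end{lem}
\begin{proof}
Let $Y_2\subset\PP^3$ be the closure of $U_2$, a surface of degree $s$. By Dimca and Papadima \cite[Theorem 1]{DP}, the complement of a hypersurface of degree $s$ in $\PP^n$ is obtained, up to homotopy, from its general hyperplane section by attaching $n$-cells. Their number is the degree of the gradient map, which is at most $(s-1)^n$. Taking $n=1,2,3$ gives $e(\PP^3\setminus Y_2)\ge 1-s^3$. Hence
\[ e(Y_2)\le 3+s^3\le d^2. \]

The reduced curve $D=Y_2\setminus U_2$ has degree $m\le s^2+d-s<2d$. A general projection maps it birationally onto a plane curve $D'$ of degree $m$, so
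\[ e(D)\ge e(D')\ge 3m-m^2\ge-4d^2. \]
Thus $e(U_2)\le5d^2$. The surface $U_2$ is affine, and $b_1(U_2)<3d$ by Lemma~\ref{lem:open}. By Theorem~\ref{thm:lefschetz},
\[ b_2(U)\le b_2(U_2)=e(U_2)-1+b_1(U_2)\le 6d^2. \]

The cone over $E$ with vertex outside $Y$ is defined by a form $A$ of degree at most $d-s$, and it does not contain $Y$. (Take $A=1$ if $E$ is empty.) The set $W\setminus U$ lies in the divisor of $AG$ on $W$, which has degree at most $d^2$. So $W_\sm\setminus U$ has at most $d^2$ components of codimension one. The localization sequence gives $b_2(W_\sm)\le b_2(U)+d^2$.
\end{proof}

\section{The Irregularity}\label{sec:irregularity}
Theorem~\ref{thm:extension} bounds the irregularity when $p_g>d^2$. In the remaining range we use an inequality of Castelnuovo--de Franchis type. We claim no novelty for this inequality. Its proof combines the Hodge index theorem with a normalization in the style of Kempf and Ness \cite{KN}.

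\begin{lem}\label{lem:isotropic}
Let $V\subset H^0(S,\Omega^1_S)$ be a subspace of dimension $n$ with $n^2>4p_g$. Then $V$ contains an isotropic subspace of dimension greater than $n/2$.
\end{lem}
\begin{proof}
We may assume that $n\ge2$. For $\omega\in V$, put $\theta_\omega=i\,\omega\wedge\overline\omega$. Give $H^0(S,K)$ the norm $\|\phi\|^2=\int_S\phi\wedge\overline\phi$. To a basis $\omega_1,\dots,\omega_n$ of $V$, attach the semipositive form $\theta=\sum_j\theta_{\omega_j}$. It is unchanged by a unitary change of basis, and its self-intersection number is
\[ \theta^2=\sum_{j,k}\|\omega_j\wedge\omega_k\|^2. \]
We claim that $\theta^2$ has infimum $0$ as the basis runs over an orbit of $\mathrm{SL}_n(\CC)$.

Suppose not. Then $\log\theta^2$ is a smooth function, bounded below, on the complete Riemannian manifold $\mathrm{SL}_n(\CC)/\mathrm{SU}(n)$. So there are points where its gradient is arbitrarily small. Its derivative in the direction of a traceless Hermitian matrix $(a_{jk})$ is
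\[ \frac{2}{\theta^2}\int_S\theta\wedge\sum_{j,k}a_{jk}\,i\,\omega_j\wedge\overline{\omega}_k. \]
Take $a_{jk}=c_j\overline c_k-\delta_{jk}/n$ with $\sum|c_j|^2=1$. We see that for every $\varepsilon>0$ there is a basis such that
\begin{equation}\label{eq:balanced}
\theta_\omega\cdot\theta\le(1/n+\varepsilon)\,\theta^2
\end{equation}
for every unit vector $\omega=\sum c_j\omega_j$.

Let $\alpha$ and $\beta$ be classes of closed semipositive $(1,1)$-forms. Write $\alpha=a\theta+\alpha'$ and $\beta=b\theta+\beta'$, with $\alpha'$ and $\beta'$ orthogonal to $\theta$. Then $a,b\ge0$, $-\alpha'^2\le a^2\theta^2$ and $-\beta'^2\le b^2\theta^2$. By the Hodge index theorem, $\alpha'\cdot\beta'\le ab\,\theta^2$. Hence $\alpha\cdot\beta\le 2ab\,\theta^2$. With \eqref{eq:balanced}, this gives
\begin{equation}\label{eq:wedge}
\|\omega\wedge\eta\|^2=\theta_\omega\cdot\theta_\eta\le2(1/n+\varepsilon)^2\,\theta^2
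\end{equation}
for all unit vectors $\omega$ and $\eta$.

Let $\kappa=\sum\phi_j\wedge\overline\phi_j$, where the $\phi_j$ form an orthonormal basis of $H^0(S,K)$. Then $\int_S\kappa=p_g$, and $\phi\wedge\overline\phi\le\|\phi\|^2\kappa$ pointwise for every $\phi\in H^0(S,K)$. Fix $x\in S$. After a unitary change of basis, $\omega_3,\dots,\omega_n$ vanish at $x$. By \eqref{eq:wedge}, at the point $x$ we have
\[ \theta\wedge\theta=2\,\omega_1\wedge\omega_2\wedge\overline{\omega_1\wedge\omega_2}\le4(1/n+\varepsilon)^2\,\theta^2\,\kappa. \]
Integrating over $S$ and letting $\varepsilon\to0$ gives $n^2\le4p_g$. This contradiction proves the claim.

The claim says that the wedge product, as an element of $\bigwedge^2V^*\otimes H^0(S,K)$, is unstable for $\mathrm{SL}(V)$. By the Hilbert--Mumford criterion, there are a basis $\omega_1,\dots,\omega_n$ and integers $w_1\le\dots\le w_n$ with sum zero such that
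\[ \omega_j\wedge\omega_k=0\quad\text{whenever } w_j+w_k\le0. \]
Since $\sum_k(w_k+w_{n+1-k})=0$, some $k\ge(n+1)/2$ satisfies $w_k+w_{n+1-k}\le0$. Then $\omega_1\wedge\omega_j=0$ for all $j\le k$. So $\omega_1,\dots,\omega_k$ are proportional over $\CC(S)$, and they span an isotropic subspace.
\end{proof}

\begin{thm}[Castelnuovo and de Franchis; see \cite{Cat}]\label{thm:cdf}
Let $X$ be a smooth projective variety, and let $I\subset H^0(X,\Omega_X^1)$ be isotropic of dimension at least $2$. Then there is a fibration $f\colon X\to B$ with $I\subset f^*H^0(B,\Omega^1_B)$.
\end{thm}

\Irregularity
\begin{proof}
Let $S$ be a general linear section of dimension $2$, and put $q=q(X)$. By the Lefschetz theorem, restriction to $S$ is bijective on holomorphic $1$-forms and injective on holomorphic $2$-forms. So $X$ and $S$ have the same isotropic subspaces. Since $b_1(S)>4d$, Theorem~\ref{thm:extension} shows that $p_g(S)\le d^2$. Lemma~\ref{lem:isotropic} therefore applies to every subspace of dimension greater than $2d$.

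Apply it first to the whole space. We get a maximal isotropic subspace $I$ of dimension $b>q/2>1$. By maximality, for every nonzero $\alpha\in I$,
\begin{equation}\label{eq:maximal}
I=\{\omega \mid \omega\wedge\alpha=0\}.
\end{equation}
Theorem~\ref{thm:cdf} gives a fibration of $X$ onto a curve of genus at least $b$.

It remains to show that $k=q-b$ is at most $d$. Since $k<b$, we may choose a subspace $V_1\subset I$ of dimension $k$. Let $V_2$ be a complement of $I$. If $k>d$, then $V_1\oplus V_2$ contains an isotropic subspace $J$ of dimension greater than $k$. For dimension reasons $J\cap V_1\ne0$. By \eqref{eq:maximal}, it follows that $J\subset I\cap(V_1\oplus V_2)=V_1$. This is impossible.
\end{proof}

\begin{exa}\label{exa:sym}
Let $\Gamma$ be a smooth plane curve of degree $a$. Then $S=\Sym^2\Gamma\subset\Sym^2\PP^2\subset\PP^5$ is a smooth surface with
\[ d=a^2,\qquad q(S)=(a-1)(a-2)/2. \]
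The map $\bigwedge^2H^0(S,\Omega_S^1)\to H^0(S,K)$ is bijective. So $S$ maps onto no curve of genus at least $2$, while $q(S)/d\to1/2$.
\end{exa}

\section{The Rank of the N\'eron--Severi Group}\label{sec:rank}
Here we apply the monodromy argument of Noether and Lefschetz to the hyperplane sections of $W$. Since $W$ may be singular, we obtain the required irreducibility from the Radon transform.

\begin{thm}[Brylinski {\cite[\S5]{Bry}}]\label{thm:radon}
Let $p_1$ and $p_2$ be the projections from the universal hyperplane to $\PP^N$ and to its dual $\check\PP^N$. The functor
\[ P\longmapsto{}^p\mathcal H^0\bigl(Rp_{2*}\,p_1^*P[N-1]\bigr) \]
induces an equivalence between the categories of perverse sheaves, modulo constant ones, on $\PP^N$ and on $\check\PP^N$.
\end{thm}

\Rank
\begin{proof}
If $p_g\le4d^2$, then $h^{1,1}(S)\le46d^2$ by Lemma~\ref{lem:numerical}(c), and the constant family suffices. So suppose that $p_g>4d^2$, and take $\varphi\colon W\to\PP^5$ from Section~\ref{sec:extension}. Let $T\subset\check\PP^5$ be the open set of hyperplanes $t$ whose preimage $S_t$ is smooth and contained in $W_\sm$. By Lemma~\ref{lem:section}, the surface $S$ is a member of this family. Let $\mathbb H$ be the local system on $T$ with fibers $H^2(S_t,\CC)$.

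Since $\varphi$ is finite and birational onto its image, it pushes the intersection complex of $W$ forward to that of $W'$. This is a simple perverse sheaf, and its Radon transform restricts to $\mathbb H[5]$ on $T$. By Theorem~\ref{thm:radon}, $\mathbb H$ has at most one nonconstant composition factor, counted with multiplicity. Moreover, $\mathbb H$ is semisimple \cite[Th\'eor\`eme 4.2.6]{Del}.

Let $\widetilde W\to W$ be a resolution that is an isomorphism over $W_\sm$. The incidence variety in $\widetilde W\times\check\PP^5$ is a smooth compactification of the total space of our family, and it is a $\PP^4$-bundle over $\widetilde W$. By the invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del}, every invariant class in $H^2(S_t,\CC)$ comes from $\widetilde W$, hence from $W_\sm$. By Lemma~\ref{lem:b2}, the constant part of $\mathbb H$ has rank at most $7d^2$.

For very general $t$, the subspace $(\NS S_t)\otimes\CC$ is stable under monodromy. Its codimension is at least $2p_g>8d^2$, so it cannot contain the nonconstant factor. Therefore it lies in the constant part, and its dimension is at most $7d^2$.
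\end{proof}

\begin{exa}\label{exa:rational}
A general divisor of bidegree $(a,1)$ in $\PP^2\times\PP^1\subset\PP^5$ has degree $d=2a+1$. It is the blowup of $\PP^2$ at $a^2$ points. All its deformations have Picard number $1+(d-1)^2/4$.
\end{exa}

\section{Generators of the Torsion Subgroup}\label{sec:torsion}
If $S$ is a general surface section of $X$, then $\pi_1(S)\simeq\pi_1(X)$, and $(\NS X)_\tor$ is dual to $H_1(S,\ZZ)_\tor$. So it suffices to study the latter group. We first treat fibered surfaces.

\begin{thm}[see Serrano \cite{Ser}]\label{thm:serrano}
Let $S\to B$ be a fibration with general fiber $\Phi$, and let $m_1,\dots,m_t$ be the multiplicities of its multiple fibers. Then there is an exact sequence
\[ H_1(\Phi,\ZZ)\to H_1(S,\ZZ)\to H_1(B,\ZZ)\oplus\coker\Bigl(\ZZ\to\bigoplus_{j=1}^t\ZZ/m_j\Bigr)\to0. \]
\end{thm}

\begin{lem}\label{lem:fibers}
A fibration $S\to B$ has at most $4d$ multiple fibers. If its general fiber has genus $h$, then $H_1(S,\ZZ)_\tor$ is generated by at most $2h+4d$ elements.
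\end{lem}
\begin{proof}
Let $b$ be the genus of $B$, and let $k$ be the degree of $C\to B$. A general linear projection $C\to\PP^1$ has degree $d$, and $C\to B\times\PP^1$ is birational onto its image. The Castelnuovo--Severi inequality gives $g\le kb+(k-1)(d-1)$. So the ramification divisor of $C\to B$ has degree
\[ 2g-2-k(2b-2)\le 2(k-1)d. \]
Each multiple fiber contributes at least $k/2$ to this degree. This proves the first assertion. By Theorem~\ref{thm:serrano}, the kernel of $H_1(S,\ZZ)\to H_1(B,\ZZ)$ is generated by at most $2h+4d$ elements, and this kernel contains the torsion subgroup.
\end{proof}

\begin{thm}[Golod--Shafarevich, Zelmanov \cite{Zel}]\label{thm:gs}
Let $P$ be a finitely generated pro-$\ell$ group, and put $n=\dim H^1(P,\FF_\ell)$. If $n\ge2$ and $\dim H^2(P,\FF_\ell)<n^2/4$, then $P$ contains a nonabelian free pro-$\ell$ group.
\end{thm}

\Torsion
\begin{proof}
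Case (a) follows from Theorem~\ref{thm:extension}. In the other cases we may thus assume that $p_g\le d^2$. Then $e(S)\le18d^2$ by Lemma~\ref{lem:numerical}(c).

In case (b), Theorem~\ref{thm:irregularity} gives a fibration of $S$ onto a curve of genus $b\ge d+1$. If $h$ is the genus of its general fiber, then $e(S)\ge4(b-1)(h-1)$ by \cite[III.11]{BHPV}. Hence $2h\le9d+2$, and Lemma~\ref{lem:fibers} gives at most $13d+2\le15d$ generators.

In case (c), we use the classification of surfaces. If $S$ is birational to a ruled, K3 or abelian surface, then $H_1(S,\ZZ)$ is torsion-free. Otherwise $S$ has an elliptic fibration, and Lemma~\ref{lem:fibers} applies with $h=1$.

In case (d), let $P$ be the pro-$\ell$ completion of $\pi_1(S)$, and put
\[ n=\dim H^1(P,\FF_\ell)=\dim H^1(S,\FF_\ell). \]
It suffices to show that $n\le15d$. The maps $H^2(P,\FF_\ell)\to H^2(\pi_1(S),\FF_\ell)\to H^2(S,\FF_\ell)$ are injective. If $n>15d$, then Poincar\'e duality gives
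\[ \dim H^2(P,\FF_\ell)\le e(S)-2+2n<\left(\frac{18}{225}+\frac2{15}\right)n^2<\frac{n^2}4. \]
By Theorem~\ref{thm:gs}, this contradicts (d).
\end{proof}

The next example shows that linear growth is attained in Theorem~\ref{thm:torsion}, and that the order of the torsion can grow faster than exponentially in $d$.

\begin{exa}\label{exa:elliptic}
Let $m\ge4$, and let $\mu_m$ act on the plane curve $\Gamma=\{x^m+y^m=z^m\}$ by scaling $z$. Let it act on an elliptic curve $A$ by translation by a cyclic subgroup of order $m$. The diagonal action is free, so $S=(\Gamma\times A)/\mu_m$ is smooth. It lies in
\[ (\PP^2\times A)/\mu_m=\PP(M\oplus M\oplus M'), \]
where $M$ and $M'$ are line bundles of degree $3$ on $A/\mu_m$. The tautological bundle is very ample, since $M$ and $M'$ are. Its pullback to $\Gamma\times A$ is an exterior product of line bundles of degrees $m$ and $3m$. Hence it embeds $S$ with degree $d=6m$.

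The fibration $S\to\Gamma/\mu_m=\PP^1$ has elliptic general fiber and $m$ fibers of multiplicity $m$. By Theorem~\ref{thm:serrano}, $H_1(S,\ZZ)$ surjects onto $(\ZZ/m)^{m-1}$. Since $b_1(S)=2$, the group $(\NS S)_\tor$ needs at least $d/6-3$ generators, and
\[ \#(\NS S)_\tor\ge(d/6)^{d/6-3}. \]
\end{exa}

The case that our method leaves open is that of a surface of general type with $p_g\le d^2$ and $q\le2d$ whose pro-$\ell$ fundamental group satisfies the hypothesis of Theorem~\ref{thm:gs}. We know no substitute for Lemma~\ref{lem:isotropic} with coefficients in $\FF_\ell$.

\begin{qst}
Is there a constant $c$ such that, for every smooth complex projective variety $X$ of degree $d$, the group $(\NS X)_\tor$ has at most $cd$ generators and order at most $d^{cd}$?
\end{qst}

\end{document}
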